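\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator*{\E}{\mathbf{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Row}{\mathrm{R}^{\mathrm{ow}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}[1]{\left\|#1\right\|_{W}}

\title{The one-way communication complexity of estimating\\ earth mover distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alice and Bob hold probability distributions $p$ and $q$ on a metric space and
want to approximate the earth mover distance
\[
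 W(p,q)=\min_{\pi\text{ a coupling of }p,q}\ \E_{(a,b)\sim\pi}[\dist(a,b)]
\]
within a factor $D$. With the independent coupling in place of the best one,
this would be the distributed estimation problem of Gopalan, Meka, Raghavendra,
Singhal and Wigderson. For the best coupling on the $d$-dimensional Hamming
cube, the strongest lower bound we know of is $\Omega(d/D)$ bits, proved by
Andoni, Indyk and Krauthgamer in 2008. We show that one-way protocols need
exponentially more.
\begin{itemize}
\item \textbf{Exponential lower bound.} A randomized one-way protocol for the
cube must send $\Omega(D^{-3})\cdot2^{\Omega(d/D)}$ bits.

\item \textbf{Sketching and streaming.} For multisets of $n$ points in dimension
$\log n$, every constant-factor sketch or one-pass algorithm needs
$n^{\Omega(1)}$ bits, even without deletions. With polylogarithmic space the
approximation factor is $\Omega(\log n/\log\log n)$. The classical $O(\log n)$
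factor is therefore optimal up to $\log\log n$.

\item \textbf{Other metrics.} The bound holds in any space that carries a
suitable small-set expander. We obtain $n^{\Omega(1/D^2)}$ for Euclidean
distance and $n^{\Omega(1/D)}$ for bounded-degree expanders, again up to a
factor $O(D^3)$.

\item \textbf{A square-root technique.} We analyze a message through the Fourier
spectrum of the \emph{square root} of its smoothed indicator. The resulting
estimates lose a factor linear in the message length, where the direct
Fourier argument loses an exponential one.
\end{itemize}
\end{abstract}

\section{Introduction}

In the distributed estimation problem of Gopalan, Meka, Raghavendra, Singhal and
Wigderson \cite{GMRSW25}, two players with distributions $p$ and $q$ estimate
$\E_{a\sim p,\,b\sim q}[f(a,b)]$. One of their examples takes $f$ to be a metric.
The resulting number does not say how close $p$ is to $q$, since it can be large
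even when $p=q$. To obtain a distance, the players must replace the independent
coupling by the best one.

\begin{definition}[Transport estimation]
Let $(V,\dist)$ be a finite metric space known to both players. Alice receives a
distribution $p$ on $V$ and Bob receives a distribution $q$ on $V$. A protocol is
a \emph{$D$-approximation} if, on every input, with probability at least $2/3$
it outputs a number in $[W(p,q),\,D\cdot W(p,q)]$.
\end{definition}

\paragraph{Independent versus optimal couplings.}
For the independent coupling, sending samples is already a one-way protocol
whose cost is polynomial in the length of a point and the inverse error. The
results of \cite{GMRSW25} determine how much a second round improves that
polynomial. For the optimal coupling the more basic question was unanswered: in
high dimension, does \emph{any} message of polynomial length give a
constant-factor approximation? We show that none does.

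\subsection{Motivation}

\paragraph{Sketching.}
Charikar \cite{Cha02} and Indyk and Thaper \cite{IT03} approximated $W$ by
embedding it into $\ell_1$ through random trees. For $n$ points in $\zo^d$, such
an embedding achieves distortion $O(\log n\log d)$ \cite{AIK08}, and it yields
sketches of polylogarithmic size. Khot and Naor \cite{KN06} proved that embedding
$W$ on $\zo^d$ into $\ell_1$ requires distortion $\Omega(d)$. A sketch need not
come from an embedding, however. For arbitrary protocols, Andoni, Indyk and
Krauthgamer \cite{AIK08} proved a bound of $\Omega(d/D)$ bits. That is no more
than the length of a single point, and it leaves room for a constant-factor
sketch of size $\mathrm{poly}(d)$.

\paragraph{Geometric streaming.}
Earth mover distance and minimum spanning tree cost have been studied side by
side since the work of Indyk \cite{Ind04}. Chen, Jayaram, Levi and Waingarten
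\cite{CJLW22} gave $\tilde O(\log n)$-approximations to both in polylogarithmic
space. For $W$, their algorithm takes two passes, or one pass with an additive
error. Logarithmic lower bounds on the approximation factor were known only for
constant space. We know of no earlier result that rules out a constant-factor
one-pass algorithm for $W$ in polylogarithmic space.

\subsection{Our results}

\subsubsection{Preliminaries and notation}

In a one-way protocol of cost $C\ge1$, Alice sends one of at most $2^C$ messages
and Bob produces the output. The players share unlimited randomness. We write
$\Row_D(V)$ for the least cost of a one-way $D$-approximation that is only
required to work when $p$ and $q$ are uniform on multisets of size $|V|$.
Restricting the inputs in this way makes lower bounds stronger. Throughout,
$D\ge1$.

\subsubsection{Lower bounds}

\begin{theorem}[See Theorem~\ref{thm:cube}]\label{thm:main}
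There is an absolute constant $c>0$ such that, for the Hamming metric and all
$d\ge140$,
\[
 \Row_D(\zo^d)\ \ge\ \frac{c}{D^3}\cdot2^{cd/D}.
\]
\end{theorem}

\begin{corollary}\label{cor:stream}
Let $n=2^d$. Suppose that a sketch of $s$ bits, or a one-pass insertion-only
streaming algorithm with $s$ bits of memory, gives a $D$-approximation to the
earth mover distance between two multisets of $n$ points in $\zo^d$. Then
\[
 s\ \ge\ cD^{-3}n^{c/D}
 \qquad\text{and}\qquad
 D=\Omega\!\left(\frac{\log n}{\log(s\log n)}\right).
\]
\end{corollary}

\begin{proof}
Alice sends her sketch, or the memory state after her points have been inserted.
This gives the first bound. The second is immediate if $D>d$. Otherwise the
first bound gives $cd/D\le\log_2(sd^3/c)$.
\end{proof}

On the cube, $\frac12\|p-q\|_1\le W(p,q)\le\frac d2\|p-q\|_1$. An $\ell_1$ sketch
\cite{Ind06} therefore gives an $O(d)$-approximation with $\mathrm{poly}(d)$
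bits, without using the geometry at all. Theorem~\ref{thm:main} says that no
message of length $\mathrm{poly}(d)$ improves on this by more than a factor
$O(\log d)$.

Theorem~\ref{thm:main} follows from a criterion for general metric spaces
(Theorem~\ref{thm:general}), which has two further consequences.
\begin{itemize}
\item \textbf{Euclidean distance.} For $\zo^d$ with the $\ell_2$ metric, the cost
is at least $cD^{-3}2^{cd/D^2}$ (Theorem~\ref{thm:cube}). Polylogarithmic space
thus forces $D=\Omega(\sqrt{\log n/\log\log n})$.
\item \textbf{Expanders.} For the shortest-path metric of a bounded-degree
expander on $N$ vertices, the cost is at least $cD^{-3}N^{c/D}$
(Theorem~\ref{thm:expander}).
\end{itemize}

\subsection{Overview of the lower bound}

\paragraph{The hard distribution.}
Alice receives a uniformly random subset $x$ of $V$. Bob receives the symmetric
difference $y=x+z$, where $z$ is a sparse set of about $m$ points. Their common
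points cancel, leaving a unit of mass with a random sign at each point of $z$.
If the points of $z$ are independent and uniform, each unit has to travel far.
If they come in tight clusters, most of the mass cancels inside its cluster. So
Bob must tell a scattered $z$ from a clustered one. In both cases we also add a
smaller number $m_0$ of independent noise points to $z$.

\paragraph{The case of parities.}
Suppose first that Alice sends the parities of $x$ on some fixed sets $S$. Bob
then learns the parities of $z$ on those sets. If $S$ has density much larger
than $1/m_0$, the noise makes its parity useless. If $S$ has small density, then
by small-set expansion a cluster that meets $S$ almost always meets it exactly
once. To such a set, the points of a cluster look independent.

\paragraph{General messages.}
An arbitrary $C$-bit message places $x$ in a set of density about $2^{-C}$. The
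Fourier transforms of our two distributions differ by a polynomially small
amount, but applying Cauchy--Schwarz to such a set loses a factor $2^{C/2}$. This
argument stops at $C=O(\log|V|)$.

We instead smooth the indicator of the set with the noise and write the result
as $\phi^2$. An entropy argument shows that most of the Fourier weight of $\phi$
lies on sets of density $O(C/m_0)$. We then expand the effect of one cluster on
$\phi^2$ by the product rule. The terms that involve a single point of the
cluster agree exactly with those for independent points. Each remaining term is
a product of two functions, so its $L_1$ norm can be bounded by Parseval's
identity in terms of $\|\phi\|_2^2$. This is the $L_1$ norm of the original
indicator, and so the density of the set causes no loss.

\subsection{Conclusion and future work}

Our results determine, up to a factor $\log d$, how well a message of polynomial
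length can approximate $W$ on the cube. They leave several questions open.
\begin{itemize}
\item What is the complexity with more rounds? Our hard distribution is easy
with two rounds (Remark~\ref{rem:two}), so we prove nothing about multi-pass
algorithms. There the bound of \cite{AIK08} remains the best that we know.
\item Is there a constant-factor sketch of polylogarithmic size in the plane?
Planar grids are not small-set expanders, and our criterion does not apply.
\item What happens with a constant additive error, as in \cite{GMRSW25}? In our
instances $p$ and $q$ share all but a polynomially small fraction of their mass,
so the lower bound concerns multiplicative approximation.
\item Does $2^{O(d/D)}$ suffice for all intermediate values of $D$?
\end{itemize}

\section{A square-root technique for one-way lower bounds}\label{sec:sqrt}

No metric is needed in this section. Let $V$ be a set of size $N$, and identify
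subsets of $V$ with vectors in $\F_2^V$. Let $P$ be a doubly stochastic matrix
indexed by $V$. For $S\subseteq V$ define
\[
 \alpha(S)=\frac{|S|}{N},\qquad
 \beta(S)=\E_{w\in V}\big[P(w,S)^2\big],
 \qquad\text{where }P(w,S)=\sum_{v\in S}P(w,v).
\]
Since $P(w,S)\le1$ and its mean is $\alpha(S)$, we have $\beta(S)\le\alpha(S)$.

\begin{definition}[Scattered and clustered sets]\label{def:z}
Fix reals $m,m_0>0$ and an integer $t\ge2$. A \emph{cluster} is a tuple
$U=(u_1,\dots,u_t)$ obtained by choosing a uniform center $w\in V$ and then
drawing the $u_j$ independently from $P(w,\cdot)$.
\begin{itemize}
\item For the \emph{scattered set} $z_0$, draw $\mathrm{Poisson}(m+m_0)$ uniform
points.
\item For the \emph{clustered set} $z_1$, draw $\mathrm{Poisson}(m/t)$ clusters
and $\mathrm{Poisson}(m_0)$ uniform \emph{noise points}.
\end{itemize}
All draws are independent. In each case the set consists of the points that were
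drawn an odd number of times.
\end{definition}

Each point of a cluster is uniform on $V$. Two given points of a cluster both lie
in $S$ with probability $\beta(S)$.

\begin{theorem}\label{thm:hide}
Let $M$ be a function on $\F_2^V$ that takes at most $2^C$ values, where
$C\ge1$. Let $x\in\F_2^V$ be uniform and independent of $z_0$ and $z_1$. Put
\[
 \alpha=\frac{160\,C}{m_0},\qquad
 \beta=\max\{\beta(S):\alpha(S)\le\alpha\}.
\]
Then the total variation distance between $(M(x),\,x+z_0)$ and
$(M(x),\,x+z_1)$ is at most
\[
 \frac1{20}+14\,mt\sqrt{\alpha\beta}.
\]
\end{theorem}

\subsection{Preliminaries}

Norms and expectations of real functions on $\F_2^V$ refer to the uniform
measure. We write $g=\sum_S\hat g(S)\chi_S$ for the Fourier expansion, where
$\chi_S(x)=(-1)^{\sum_{v\in S}x_v}$.

Let $\tau_v$ be the operator that flips coordinate $v$, so that
$(\tau_vg)(x)=g(x+e_v)$. For a cluster $U$, let
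$\tau_U=\tau_{u_1}\cdots\tau_{u_t}$. Define
\[
 L=\E_{v\in V}[\tau_v-I],\qquad L'=\E_U[\tau_U-I].
\]
For $s\ge0$, the operator $e^{sL}$ averages a function over shifts by
$\mathrm{Poisson}(s)$ uniform points. Likewise $e^{sL'}$ averages over shifts by
$\mathrm{Poisson}(s)$ clusters. These operators commute, and none of them
increases the $L_1$ norm. With
\[
 K_0=e^{mL},\qquad K_1=e^{(m/t)L'},
\]
we have, for $b\in\zo$,
\begin{equation}\label{eq:avg}
 \E_{z_b}[g(y+z_b)]=(K_b\,e^{m_0L}g)(y).
\end{equation}
For each value $a$ taken by $M$, let $\mathbf 1_a$ be the indicator of
$M^{-1}(a)$.

\subsection{The square root of a smoothed message}

\begin{lemma}\label{lem:smooth}
There is an $s\in(0,m_0)$ such that the functions
$\phi_a=\sqrt{e^{sL}\mathbf 1_a}$ satisfy $\sum_a\|\phi_a\|_2^2=1$ and
\[
 \sum_a\sum_S\alpha(S)\,\hat\phi_a(S)^2\ \le\ \frac{C}{10\,m_0}.
\]
\end{lemma}

\begin{proof}
Write $h_a=e^{sL}\mathbf 1_a$, leaving the dependence on $s$ implicit. At every
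point, the values $h_a$ form a probability distribution over at most $2^C$
messages. This gives the first claim. It also shows that
\[
 H(s)=-\sum_a\E[h_a\ln h_a]
\]
lies in $[0,C\ln2]$. The function $H$ is continuous on $[0,\infty)$. It is
differentiable for $s>0$, since then every $h_a$ is strictly positive.

We have $\E[Lh_a]=0$, and each $\tau_v$ is a measure-preserving involution.
Therefore
\[
 H'(s)=-\sum_a\E[(Lh_a)\ln h_a]
 =\frac12\sum_a\E_v\E\big[(h_a-\tau_vh_a)(\ln h_a-\ln\tau_vh_a)\big].
\]
For $\xi,\zeta>0$, Cauchy--Schwarz applied to $\int_\zeta^\xi u^{-1/2}\,du$ gives
$(\xi-\zeta)(\ln\xi-\ln\zeta)\ge4(\sqrt\xi-\sqrt\zeta)^2$. The operator
$I-\tau_v$ multiplies $\chi_S$ by $2$ if $v\in S$, and by $0$ otherwise. Hence
\[
 H'(s)\ \ge\ 2\sum_a\E_v\|\phi_a-\tau_v\phi_a\|_2^2
 \ =\ 8\sum_a\sum_S\alpha(S)\,\hat\phi_a(S)^2 .
\]
By the mean value theorem, some $s\in(0,m_0)$ has $H'(s)\le(C\ln2)/m_0$. The
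lemma follows because $(\ln2)/8<1/10$.
\end{proof}

\subsection{The effect of one cluster on a square}

The operator $L'-tL$ compares one cluster with $t$ independent points. We bound
it in $L_1$ on squares of functions with small spectrum.

\begin{lemma}\label{lem:square}
Let $\psi$ be a real function with $\hat\psi(S)=0$ whenever $\alpha(S)>\alpha$.
Then
\[
 \big\|(L'-tL)(\psi^2)\big\|_1\ \le\ 28\,t^2\sqrt{\alpha\beta}\;\|\psi\|_2^2 .
\]
\end{lemma}

\begin{proof}
We may assume $\|\psi\|_2=1$. For a cluster $U$, define the functions
\[
 g_j=(I-\tau_{u_j})\psi,\qquad
 G=\sum_{j=1}^tg_j,\qquad
 E=(I-\tau_U)\psi-G .
\]
Every shift $\tau$ satisfies
\[
 (\tau-I)(\psi^2)=-2\psi\cdot(I-\tau)\psi+\big((I-\tau)\psi\big)^2 .
\]
Since each $u_j$ is uniform, $tL=\E_U\sum_j(\tau_{u_j}-I)$. Applying the identity
to $\tau_U$ and to each $\tau_{u_j}$ gives
\begin{align}
 (L'-tL)(\psi^2)
 &=\E_U\Big[-2\psi E+(G+E)^2-\sum_jg_j^2\Big]\notag\\
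 &=-2\psi\,\E_U[E]\ +\ \E_U\Big[\sum_{i\ne j}g_ig_j\Big]
   \ +\ \E_U[E^2]\ +\ 2\E_U[GE].\label{eq:four}
\end{align}

Let $k_S$ be the number of indices $j$ with $u_j\in S$. Then
$\tau_U\chi_S=(-1)^{k_S}\chi_S$, and so
\[
 \hat G(S)=2k_S\,\hat\psi(S),\qquad
 \hat E(S)=-4\lfloor k_S/2\rfloor\,\hat\psi(S).
\]
For every integer $k\ge0$ we have
$\lfloor k/2\rfloor\le\lfloor k/2\rfloor^2\le\binom k2$. Also $k_S^2\le tk_S$.
Thus, for every $S$ in the support of $\hat\psi$,
\begin{equation}\label{eq:mom}
 \E_U\lfloor k_S/2\rfloor\le\E_U\lfloor k_S/2\rfloor^2
 \le\binom t2\beta(S)\le\frac{t^2\beta}{2},
 \qquad \E_U[k_S^2]\le t^2\alpha .
\end{equation}
We now bound the $L_1$ norms of the four terms in \eqref{eq:four}.

\smallskip\noindent\emph{First term.}
By \eqref{eq:mom} and Parseval, $\|\E_U[E]\|_2\le2t^2\beta$. Cauchy--Schwarz then
gives $\|2\psi\,\E_U[E]\|_1\le4t^2\beta$.

\smallskip\noindent\emph{Second term.}
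Given the center $w$, the functions $g_j$ are independent. Their common mean
$\bar g_w$ has Fourier coefficients $2P(w,S)\hat\psi(S)$. The term therefore
equals $t(t-1)\E_w[\bar g_w^{\,2}]$, and its $L_1$ norm is
\[
 t(t-1)\sum_S4\beta(S)\,\hat\psi(S)^2\ \le\ 4t^2\beta .
\]

\smallskip\noindent\emph{Third term.}
Its $L_1$ norm is $\E_U\|E\|_2^2$, which is at most $8t^2\beta$ by
\eqref{eq:mom}.

\smallskip\noindent\emph{Fourth term.}
By \eqref{eq:mom}, $\E_U\|G\|_2^2\le4t^2\alpha$. By Cauchy--Schwarz, the $L_1$
norm is at most $2\sqrt{4t^2\alpha\cdot8t^2\beta}\le12t^2\sqrt{\alpha\beta}$.

\smallskip
The total is at most $16t^2\beta+12t^2\sqrt{\alpha\beta}$, and $\beta\le\alpha$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hide}}

\begin{proof}
By \eqref{eq:avg}, the probability that $M(x)=a$ and $x+z_b=y$ is
$2^{-N}(K_be^{m_0L}\mathbf 1_a)(y)$. Take $s$ and $\phi_a$ from
Lemma~\ref{lem:smooth}. Since $e^{(m_0-s)L}$ is an $L_1$ contraction that
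commutes with $K_0$ and $K_1$, the total variation distance equals
\begin{equation}\label{eq:tv}
 \frac12\sum_a\big\|(K_1-K_0)\,e^{m_0L}\mathbf 1_a\big\|_1
 \ \le\ \frac12\sum_a\big\|(K_1-K_0)(\phi_a^2)\big\|_1 .
\end{equation}

\paragraph{Step 1: Truncation.}
Let $\psi_a$ be the part of the Fourier expansion of $\phi_a$ on the sets with
$\alpha(S)\le\alpha$. By Lemma~\ref{lem:smooth} and Markov's inequality,
\[
 \sum_a\|\phi_a-\psi_a\|_2^2\le\frac{C}{10\,m_0\,\alpha}=\frac1{1600}.
\]
Also $\sum_a\|\psi_a\|_2^2\le1$, so $\sum_a\|\phi_a+\psi_a\|_2^2\le4$.
Cauchy--Schwarz gives $\sum_a\|\phi_a^2-\psi_a^2\|_1\le1/20$. The operator
$K_1-K_0$ has norm at most $2$ on $L_1$. Replacing each $\phi_a$ by $\psi_a$
therefore changes the right side of \eqref{eq:tv} by at most $1/20$.

\paragraph{Step 2: Interpolation.}
Differentiating $e^{\lambda(m/t)L'}e^{(1-\lambda)mL}$ with respect to $\lambda$
gives
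\[
 K_1-K_0=\Big(\int_0^1e^{\lambda(m/t)L'}\,e^{(1-\lambda)mL}\,d\lambda\Big)
 \cdot\frac mt\,(L'-tL).
\]
The integral is an $L_1$ contraction. By Lemma~\ref{lem:square},
\[
 \frac12\sum_a\big\|(K_1-K_0)(\psi_a^2)\big\|_1
 \le\frac{m}{2t}\cdot28\,t^2\sqrt{\alpha\beta}\,\sum_a\|\psi_a\|_2^2
 \le14\,mt\sqrt{\alpha\beta}.
\]
Adding the error from Step~1 proves the theorem.
\end{proof}

\section{Lower bounds from small-set expansion}\label{sec:emd}

We now apply Theorem~\ref{thm:hide} to transport estimation.

\begin{theorem}\label{thm:general}
Let $(V,\dist)$ be a metric space with $N$ points and diameter $\Delta$. Let $P$
be a doubly stochastic matrix on $V$. Suppose that $r,R,\eps>0$ and $m\ge200$
satisfy the following conditions.
\begin{enumerate}
\item \emph{Short steps.} For uniform $w$ and $u\sim P(w,\cdot)$, we have
$\E[\dist(w,u)]\le r$.
\item \emph{Small balls.} Every open ball of radius $R$ contains at most
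$N/(200m^2)$ points.
\item \emph{Small-set expansion.} If $\alpha(S)\le m^{-1/2}$, then
$\beta(S)\le\eps\,\alpha(S)$.
\end{enumerate}
Then for every $D$ with $1\le D<R/(240r)$,
\[
 \Row_D(V)\ \ge\ \frac{(r/\Delta)^3}{25000}\cdot\min\big(m^{1/2},\,\eps^{-1/2}\big).
\]
\end{theorem}

\subsection{The reduction}

For a signed measure $\mu$ on $V$ with total mass zero, let
\[
 \tr{\mu}=\max\Big\{\sum_vg(v)\mu(v)\ :\ g\text{ is $1$-Lipschitz}\Big\}.
\]
This is a norm, and Kantorovich--Rubinstein duality states that
$W(p,q)=\tr{p-q}$. We write $[v]$ for the unit mass at $v$, so that
$\tr{[u]-[v]}=\dist(u,v)$.

Put $\delta=r/\Delta$. Condition~2 implies $R\le\Delta$, so $\delta<1/240$. We
use Definition~\ref{def:z} with the given $m$ and with
\[
 m_0=\delta m,\qquad t=\lceil\delta^{-2}\rceil\le2\delta^{-2}.
\]
Fix a point $o\in V$. For $x\in\F_2^V$, let $p_x$ be uniform on the multiset
formed by the points of $x$ and $N-|x|$ copies of $o$. This multiset has size
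$N$. If $y=x+z$, then
\[
 N\cdot W(p_x,p_y)=\tr{\mu},\qquad\text{where }\
 \mu=\sum_{v\in z}\sigma_v\big([v]-[o]\big),\quad\sigma_v=2x_v-1 .
\]
When $x$ is uniform and independent of $z$, the signs $\sigma_v$ are uniform,
independent of each other, and independent of $z$.

\begin{lemma}\label{lem:yes}
If $z=z_1$, then $\tr{\mu}\le60\,mr$ with probability at least $19/20$.
\end{lemma}

\begin{proof}
Without looking at $x$, assign each $v\in z$ either to one cluster in which it
was drawn, or to the noise if it was drawn as a noise point. Consider a cluster
with center $w$, and let $Z$ be the set of points assigned to it. Its
contribution to $\mu$ is
\[
 \sum_{v\in Z}\sigma_v\big([v]-[w]\big)
 +\Big(\sum_{v\in Z}\sigma_v\Big)\big([w]-[o]\big).
\]
By Condition~1, the first sum has expected norm at most $tr$. Since $|Z|\le t$,
the second term has expected norm at most $\sqrt t\,\Delta$. Each noise point
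contributes at most $\Delta$. Hence
\[
 \E\tr{\mu}\ \le\ \frac mt\big(tr+\sqrt t\,\Delta\big)+m_0\Delta\ \le\ 3mr .
\]
Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:no}
If $z=z_0$, then $\tr{\mu}\ge mR/4$ with probability at least $19/20$.
\end{lemma}

\begin{proof}
The number of points drawn is Poisson with mean $\nu\in[m,2m]$. By Chebyshev's
inequality, it is less than $m/2$ with probability at most $4/\nu\le1/50$. Among
the drawn points together with $o$, the expected number of pairs at distance
less than $R$ is at most
\[
 \frac{\nu^2/2+\nu}{200m^2}\le\frac1{50},
\]
by Condition~2. So with probability at least $24/25$ we have $|z|\ge m/2$, and
the points of $z$ are at distance at least $R$ from each other and from $o$.

On this event, define
\[
 g(u)=\sum_{v\in z}\sigma_v\max\big(0,\;R/2-\dist(v,u)\big).
\]
The summands are $1$-Lipschitz and have disjoint supports. If $u$ and $u'$ lie in
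the supports belonging to distinct points $v$ and $v'$, then
\[
 |g(u)-g(u')|\le R-\dist(v,u)-\dist(v',u')\le\dist(u,u').
\]
For any other pair, $g$ agrees with a single summand at both points. So $g$ is
$1$-Lipschitz. Since $g(o)=0$ and $g(v)=\sigma_vR/2$ for $v\in z$, we get
$\tr{\mu}\ge|z|R/2\ge mR/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Consider a one-way $D$-approximation of cost $C$. If $C>\delta\sqrt m/160$, the
claimed bound holds. So assume that $C\le\delta\sqrt m/160$.

Run the protocol on $(p_x,p_{x+z})$ with $x$ uniform. Let Bob accept if $N$ times
the estimate is less than $mR/4$. We have $D\cdot60mr<mR/4$. By
Lemmas~\ref{lem:yes} and~\ref{lem:no}, Bob accepts with probability at least
$2/3-1/20$ when $z=z_1$, and at most $1/3+1/20$ when $z=z_0$. The difference is
at least $7/30$. Fix the randomness of the protocol so that this difference is
preserved. Alice's message is now a function $M(x)$, and Bob's decision is a
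function of $(M(x),x+z)$. Theorem~\ref{thm:hide} gives
\[
 14\,mt\sqrt{\alpha\beta}\ \ge\ \frac7{30}-\frac1{20}=\frac{11}{60},
 \qquad\text{where }\alpha=\frac{160C}{\delta m}.
\]
Our assumption on $C$ means that $\alpha\le m^{-1/2}$, so Condition~3 gives
$\beta\le\eps\alpha$. Therefore
\[
 \frac{11}{60}\ \le\ 14\,mt\,\alpha\sqrt\eps\ \le\ \frac{4480\,C\sqrt\eps}{\delta^3}.
\]
It follows that $C\ge\delta^3\eps^{-1/2}/25000$.
\end{proof}

\begin{remark}\label{rem:two}
The restriction to one message is essential for this distribution. With two
messages, Bob can first send an $\F_2$-linear $\ell_0$-sampling sketch of $y$
\cite{JST11}, from which Alice recovers a random point $v\in z$. She replies with
$v$ and a fingerprint of $x$ on the other points within distance less than $R$ of
$v$. Bob then learns whether $v$ is isolated in $z$. This takes
$\mathrm{polylog}(N)$ bits.
\end{remark}

\subsection{Lower bounds for specific spaces}

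For the cube we use the Bonami--Beckner hypercontractive inequality
\cite[Chapter~9]{OD14}.

\begin{fact}\label{fact:hyp}
Let $0\le\theta\le1/2$ and $\rho=1-2\theta$. Let $P$ be the matrix on $\zo^d$
that flips each coordinate independently with probability $\theta$. Then
$\|Pg\|_2\le\|g\|_{1+\rho^2}$ for every real function $g$, where the norms refer
to the uniform measure.
\end{fact}

\begin{theorem}\label{thm:cube}
Let $\kappa\ge1$ and $d\ge140$, and give $\zo^d$ the $\ell_\kappa$ metric. Then
\[
 \Row_D(\zo^d)\ \ge\ \frac{1}{25000\,(1000D)^3}\cdot
 2^{\,d/(64\,(1000D)^\kappa)} .
\]
\end{theorem}

The case $\kappa=1$ is Theorem~\ref{thm:main}, and $\kappa=2$ is the Euclidean
bound.

\begin{proof}
The distance is the $\kappa$-th root of the Hamming distance, so
$\Delta=d^{1/\kappa}$. Set
\[
 \delta=\frac1{1000D},\qquad \theta=\delta^\kappa,\qquad r=\delta\Delta,\qquad
 R=(d/4)^{1/\kappa},\qquad m=2^{d/16},
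\]
and let $P$ be as in Fact~\ref{fact:hyp}. Since $R\ge\Delta/4$, we have
$R/(240r)\ge1000D/960>D$. We check the three conditions of
Theorem~\ref{thm:general}.

A step flips $\theta d$ coordinates on average. By concavity its expected length
is at most $(\theta d)^{1/\kappa}=r$, which is Condition~1.

By Hoeffding's inequality, a ball of Hamming radius $d/4$ has density at most
$e^{-d/8}$. For $d\ge140$ we have $m\ge200$ and
$200m^2e^{-d/8}=200(2/e)^{d/8}\le1$. This is Condition~2.

Finally,
\[
 \frac{2}{1+\rho^2}-1\ \ge\ \frac{1-\rho^2}{2}\ =\ 2\theta(1-\theta)\ \ge\ \theta .
\]
Fact~\ref{fact:hyp}, applied to the indicator of $S$, gives
$\beta(S)\le\alpha(S)^{2/(1+\rho^2)}\le\alpha(S)^{1+\theta}$. So Condition~3
holds with $\eps=m^{-\theta/2}$.

Theorem~\ref{thm:general} now gives the bound $\delta^3m^{\theta/4}/25000$, as
claimed.
\end{proof}

\begin{theorem}\label{thm:expander}
For every integer $k\ge3$ and every $0<\lambda<1$ there are constants $c>0$ and
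$N_0$ with the following property. Let $V$ be the shortest-path metric of a
$k$-regular graph on $N\ge N_0$ vertices. Suppose that all but one of the
eigenvalues of its random walk matrix lie in $[-\lambda,\lambda]$. Then
\[
 \Row_D(V)\ \ge\ cD^{-3}N^{c/D}.
\]
\end{theorem}

\begin{proof}
Implied constants may depend on $k$ and $\lambda$. The eigenvalue bound gives
$\Delta=O(\log N)$. Set
\[
 R=\tfrac12\log_kN,\qquad m=N^{1/5},\qquad r=\Big\lfloor\frac{R}{250D}\Big\rfloor .
\]
If $r=0$, then $N^{1/D}\le k^{500}$, and the claimed bound is below $1$ for small
enough $c$. So assume $r\ge1$. Then $r\ge R/(500D)$, and hence
$r/\Delta=\Omega(1/D)$. Also $D<R/(240r)$.

Let $P$ be the matrix of the $r$-step random walk. Condition~1 is immediate. An
open ball of radius $R$ has at most $k^{R+1}=k\sqrt N$ points, so Condition~2
holds for large $N$. Splitting the indicator of $S$ into its mean and an
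orthogonal part gives $\beta(S)\le\alpha(S)^2+\lambda^{2r}\alpha(S)$. So
Condition~3 holds with
\[
 \eps=m^{-1/2}+\lambda^{2r}\le2N^{-\Omega(1/D)} .
\]
Theorem~\ref{thm:general} gives the result.
\end{proof}

\section{Further related work}\label{sec:related}

\paragraph{Sketching in the plane.}
On the grid $[n]^2$, Andoni, Do Ba, Indyk and Woodruff \cite{ADIW09} obtain an
$O(1/\gamma)$-approximation with sketches of size about $n^{\gamma}$. Andoni,
Krauthgamer and Razenshteyn \cite{AKR15} rule out constant-factor sketches of
constant size. They use an equivalence between sketching and embedding for
norms, together with the non-embeddability theorem of Naor and Schechtman
\cite{NS07}.

\paragraph{Other geometric streaming problems.}
Chen, Cohen-Addad, Jayaram, Levi and Waingarten \cite{CCJLW23} approximate the
Euclidean minimum spanning tree cost within a constant factor in space
$n^\gamma$, for any fixed $\gamma>0$. They also prove a polynomial lower bound
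for a factor close to $1$. Khanna, Padaki, Singal and Waingarten \cite{KPSW25}
prove a polynomial lower bound for approximating the diameter within any
constant factor in streams with deletions. Their argument passes through linear
sketches. Ours treats an arbitrary message directly and needs no deletions.

\paragraph{Origins of the ingredients.}
Giving the players $x$ and $x+z$ is the standard way to compare one-way protocols
with linear sketches over $\F_2$ \cite{KMSY18}. Fourier analysis of the set of
inputs consistent with a message is also standard; see \cite{GKKRW07} and the
one-way lower bound in \cite{GMRSW25}. The comparison between entropy dissipation
and the Dirichlet form of a square root, used in Lemma~\ref{lem:smooth}, is
classical in the theory of logarithmic Sobolev inequalities \cite{DS96}. Noise on
the cube underlies the non-embeddability and communication bounds of
\cite{KN06,AIK08}, as well as the lower bounds for locality-sensitive hashing in
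\cite{MNP07,OWZ14}. The exponent $1/D$ in Theorem~\ref{thm:main} has the same
origin as the exponent in those hashing bounds. What we add is
Lemma~\ref{lem:square} and its use in Theorem~\ref{thm:hide}, which carry the
obstruction from hashing over to all one-way protocols.

\end{document}
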